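\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathbf{G}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\HS}{\mathrm{HS}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Lip}{Lip}

\begin{document}

\title[Eigenfunctions of one Hecke operator on the sphere]{Equidistribution of eigenfunctions of one Hecke operator on the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

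\begin{abstract}
Let $\phi$ be a spherical harmonic which is an eigenfunction of a \emph{single} Hecke operator of Lubotzky, Phillips and Sarnak. We prove that the mass of $\phi$ equidistributes on the sphere, with a rate, as the degree tends to infinity. This contains the conjecture of B\"ocherer, Sarnak and Schulze-Pillot, in which all the Hecke operators are assumed. We bound the multiplicities of one Hecke operator by a $2$-adic argument, and then study the Gram matrix of many Hecke translates of an eigenfunction by amplification.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Main Theorem}
Let $M$ be a compact Riemannian manifold of volume one. A sequence of $L^2$-normalized Laplace eigenfunctions $\phi$ on $M$ \emph{equidistributes} if
\begin{equation}\label{que}
\int_M a|\phi|^2\longrightarrow\int_M a\qquad\text{for all } a\in C(M).
\end{equation}
Rudnick and Sarnak \cite{RS} conjectured that in negative curvature \eqref{que} holds whenever the eigenvalue tends to infinity. On the round sphere $S^2$ the space $\HH_\ell$ of spherical harmonics of degree $\ell$ has dimension $2\ell+1$, and the answer depends on the choice of basis. The standard basis violates \eqref{que}, while a random basis satisfies it \cite{Z,V}.

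On arithmetic manifolds the Hecke operators single out a basis. For congruence hyperbolic surfaces \eqref{que} was proved for Hecke--Maass forms by Lindenstrauss \cite{Li} and Soundararajan \cite{So}. Brooks and Lindenstrauss \cite{BL} then showed that on a compact such surface \emph{one} Hecke operator is enough. Holowinsky and Soundararajan \cite{HS} proved the analogue for holomorphic forms on the modular surface, and their method has recently given a rate for Maass forms there \cite{E1,E2}.

For the sphere, B\"ocherer, Sarnak and Schulze-Pillot \cite{BSS} conjectured \eqref{que} for eigenfunctions of all the Hecke operators. Neither of the above methods applies, since the geodesic flow is periodic and there is no cusp (see \cite{N} for the difficulty caused by the absence of a cusp). Brooks, Le Masson and Lindenstrauss \cite{BLL} studied eigenfunctions of one averaging operator on $S^2$. They proved \eqref{que} along a subsequence of density one, and recorded the statement for the full sequence, for the arithmetic operators, as open. To our knowledge it has so far been proved only with all the Hecke operators and under unproved bounds for $L$-functions; see \cite{BSS} and the recent work \cite{SG}.

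In this article we prove \eqref{que} on the sphere unconditionally, for the full sequence, and with one Hecke operator. Let $B$ be the Hamilton quaternion algebra over $\Q$, with reduced norm $\nr$, and let $\OO$ be the Hurwitz order. A non-zero quaternion defines a rotation, which we denote by the same letter. For odd $n\ge1$ put
$$\mathcal S(n)=\{\alpha\in\OO\mid \nr(\alpha)=n,\ \alpha\equiv1\bmod 2\OO\}/\{\pm1\},$$
a set of $\sigma_1(n)=\sum_{d\mid n}d$ distinct rotations. The Hecke operator
$$T_n\phi(x)=\frac1{\sqrt n}\sum_{\alpha\in\mathcal S(n)}\phi(\alpha x)$$
acts on functions on $S^2$ and on $\SO(3)$. For primes $n\equiv1\bmod4$ it is the operator of \cite{LPS}. For instance, $T_5$ sums over the six rotations by $\pm\arccos(-3/5)$ about the coordinate axes.

We give $\SO(3)$ its Haar probability measure and a bi-invariant metric. A function on $\SO(3)$ has \emph{degree} $\ell$ if it is a linear combination of matrix coefficients of $\HH_\ell$. The elements of $\HH_\ell$ are the right $\SO(2)$-invariant functions of degree $\ell$.

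\begin{theorem}\label{main}
Let $n>1$ be odd and $\ell\ge16$. Let $\phi$ be an eigenfunction of $T_n$ of degree $\ell$ on $\SO(3)$, for instance a spherical harmonic, with $\|\phi\|_2=1$. Then for every Lipschitz function $a$,
$$\left|\int a|\phi|^2-\int a\right|\ll\frac{n^3\Lip(a)}{(\log\log\ell)^{1/20}},$$
where the implied constant is absolute.
\end{theorem}

Thus every orthonormal basis of $L^2(S^2)$ consisting of joint eigenfunctions of the Laplacian and $T_5$ satisfies \eqref{que}. On $\OO^\times$-invariant functions the $T_n$ are the Hecke operators of \cite{BSS}, so their conjecture is a special case. The passage from one operator to all of them rests on the following bound.

\begin{theorem}\label{mult}
Let $n>1$ be odd. Every eigenvalue of $T_n$ on $\HH_\ell$ has multiplicity $O(n^3)$, uniformly in $\ell$ and in the eigenvalue.
\end{theorem}

\subsection{Remarks}
\begin{enumerate}
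\item The trace formula gives multiplicities $O_n(\ell/\log\ell)$; see Murty and Sinha \cite{MS} for classical modular forms. The closest result to Theorem \ref{mult} known to us is that of Fu \cite{Fu}, who bounds the coinvariants of a fixed Iwasawa module against growing symmetric powers. The idea of viewing group elements as $p$-adic differential operators is present there. We need a bound that is uniform in the eigenvalue, and obtain it from a dominant-term argument of the kind used for $p$-adic differential equations \cite{DR}.

\item For an eigenfunction of all the Hecke operators we compare two facts about the Gram matrix of its Hecke translates, restricted to a small ball. In \S3 we show that this matrix has little mass on any subspace of very small relative dimension. In \S4 we show that, if the mass of the eigenfunction were biased, then the Hecke relations at small primes would force the matrix to have mass on such a subspace.

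\item In \S3 we use the amplification method, with the relation $\lambda(q)^2-\lambda(q^2)=1$, as in Iwaniec and Sarnak \cite{IS}. We also use the large sieve with long products of primes, as in Duke and Kowalski \cite{DK}. In \S4 the saving comes from the divergence of $\sum1/p$, as it does in \cite{HS} and in Tao's work \cite{Ta}. Bounding an operator away from a sparse exceptional part by means of high traces is an idea of Helfgott and Radziwi\l\l\ \cite{HR}, who work with a different graph.

\item Theorem \ref{mult} transfers other bounds as well. VanderKam \cite{V} proved $\|\phi\|_\infty\ll_\epsilon\ell^{5/12+\epsilon}$ for normalized $\OO^\times$-invariant eigenfunctions of all the Hecke operators on $S^2$. The same bound therefore holds for $\OO^\times$-invariant eigenfunctions of one $T_n$, with a constant depending on $n$.

\item We do not treat the general averaging operators of \cite{BLL}, nor approximate eigenfunctions as in \cite{BL}. Our proof needs an exact eigenspace that is preserved by the other Hecke operators.
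\end{enumerate}

\section{A 2-adic Bound for Multiplicities}
Call a quaternion \emph{primary} if it has the form $a+2(bi+cj+dk)$ with $a,b,c,d\in\Z$ and $a$ odd. These are the elements of $\OO$ that are congruent to $1$ modulo $2\OO$ and have norm congruent to $1$ modulo $4$.

\begin{lemma}\label{kernel}
Let $H\ge2$, and let $\Sigma$ be a finite set of primary quaternions of norm at most $H$ which define distinct rotations. Let $c_\gamma\in\C$, $\gamma\in\Sigma$, be not all zero. Then the kernel of $\phi\mapsto\sum_\gamma c_\gamma\phi(\gamma\,\cdot)$ on $\HH_\ell$ has dimension $O(|\Sigma|\log H)$, with an absolute implied constant.
\end{lemma}

In this section only, $|\cdot|$ denotes an extension to $\C$ of the $2$-adic absolute value, with $|2|=1/2$. We extend it to $\C(z)$ by the Gauss norm, so that the absolute value of a polynomial is the largest absolute value of a coefficient. Then $|f'|\le|f|$ for all $f\in\C(z)$. We begin with the technical part of the proof.

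\begin{lemma}\label{ode}
Let $a_0,a_1,\dots\in\C(z)$ and $N\ge0$. Suppose that $|a_N|=1$, that $|a_k|\le1$ for all $k$, and that $|a_k|<1$ for $k>N$. Then the polynomials $f$ with $\sum_ka_kf^{(k)}=0$ form a space of dimension at most $N$.
\end{lemma}

\begin{proof}
Differentiating the equation $s$ times gives $\sum_ka_{k,s}f^{(k)}=0$, where $a_{k,0}=a_k$ and $a_{k,s+1}=a_{k-1,s}+a_{k,s}'$, with $a_{-1,s}=0$. By induction on $s$,
$$|a_{N+s,s}|=1,\qquad |a_{k,s}|\le1\ \text{ for all }k,\qquad |a_{k,s}|<1\ \text{ for }k>N+s.$$

Suppose that $f_1,\dots,f_m$ are linearly independent solutions with $m>N$. Put $w_k=(f_1^{(k)},\dots,f_m^{(k)})\in\C(z)^m$. These vectors vanish for large $k$, and they span $\C(z)^m$ because the Wronskian is non-zero. Choose a non-zero $\C(z)$-linear functional $\Lambda$ which vanishes on $w_0,\dots,w_{N-1}$. Let $k_0\ge N$ be the smallest index at which $|\Lambda(w_k)|$ is maximal. In the relation
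$$\sum_ka_{k,k_0-N}\Lambda(w_k)=0$$
the term $k=k_0$ is strictly larger than every other term. For $k<k_0$ this follows from the choice of $k_0$, and for $k>k_0$ from the size of the coefficient. This contradicts the ultrametric inequality.
\end{proof}

\begin{proof}[Proof of Lemma \ref{kernel}]
Write $\iota=\sqrt{-1}\in\C$. We embed $B$ in $M_2(\C)$ by
$$bi+cj+dk\longmapsto\begin{pmatrix}c+(b-d)\iota&\sqrt2\,(c+b\iota)\\ \sqrt2\,(-c+d\iota)&-c-(b-d)\iota\end{pmatrix}.$$
This is the conjugate by $\left(\begin{smallmatrix}\sqrt2&1\\0&1\end{smallmatrix}\right)$ of the usual embedding. We identify $\HH_\ell$ with the polynomials of degree at most $2\ell$, on which $\gamma$ acts by
$$f(z)\longmapsto \nr(\gamma)^{-\ell}(\gamma_{21}z+\gamma_{22})^{2\ell}f(z+\delta_\gamma),\qquad \delta_\gamma=\frac{\gamma_{12}+(\gamma_{11}-\gamma_{22})z-\gamma_{21}z^2}{\gamma_{21}z+\gamma_{22}}.$$
If $\gamma$ is primary then $|\gamma_{22}|=1$, while $\gamma_{12}$, $\gamma_{21}$ and $\gamma_{11}-\gamma_{22}$ have absolute value at most $2^{-3/2}$. Hence $|\delta_\gamma|\le2^{-3/2}$.

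For distinct $\beta,\gamma\in\Sigma$ the difference $\delta_\gamma-\delta_\beta$ has a denominator of absolute value $1$. Its numerator is a non-zero polynomial over $\Z[\iota,\sqrt2]$, and all complex conjugates of its coefficients have modulus $O(H)$. Since $2$ is totally ramified in $\Q(\iota,\sqrt2)$, taking norms gives $|\delta_\gamma-\delta_\beta|\ge(CH)^{-1}$ with an absolute constant $C\ge1$.

An element $f$ of the kernel satisfies $\sum_\gamma b_\gamma f(z+\delta_\gamma)=0$, where the $b_\gamma\in\C(z)$ do not depend on $f$ and are not all zero. We scale them so that $\max|b_\gamma|=1$. By Taylor's formula,
$$\sum_ka_kf^{(k)}=0,\qquad a_k=\frac{s_k}{k!},\qquad s_k=\sum_\gamma b_\gamma\delta_\gamma^k.$$
As $2^{-k}\le|k!|\le1$, we have $|s_k|\le|a_k|\le2^{-k/2}$. For each $\gamma$ the quantity $b_\gamma\prod_{\beta\ne\gamma}(\delta_\gamma-\delta_\beta)$ is a linear combination of $s_0,\dots,s_{|\Sigma|-1}$. The coefficients are those of the polynomial $\prod_{\beta\ne\gamma}(T-\delta_\beta)$, so they have absolute value at most $1$. Therefore $\max_k|a_k|\ge(CH)^{-|\Sigma|}$.

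Let $N$ be the largest index at which this maximum is attained. Then $2^{-N/2}\ge(CH)^{-|\Sigma|}$, so $N\ll|\Sigma|\log H$. We divide the equation by $a_N$ and apply Lemma \ref{ode}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mult}]
The $\lambda$-eigenspace of $T_n$ lies in the kernel of $nT_n^2-n\lambda^2$. This operator is a linear combination of the rotations in $\mathcal S(n^2)$, which are primary and include the identity. Since $|\mathcal S(n)|>1$, some rotation other than the identity has a positive coefficient. By Lemma \ref{kernel} the kernel has dimension $O(\sigma_1(n^2)\log n)=O(n^3)$.
\end{proof}

\section{Hecke Translates and Amplification}
\subsection{Adelic structure}\label{adelic}
Let $\GG=B^\times/\Q^\times$, regarded as an algebraic group over $\Q$, and let $X=\GG(\Q)\backslash\GG(\A)$ with its invariant probability measure. For odd $p$ let $K_p\cong\PGL_2(\Z_p)$ be the image of $\OO_p^\times$. Let $K_2$ be the image of $1+2\OO_2$, a normal subgroup of finite index in $\GG(\Q_2)$, and put $K=\prod_pK_p$. The order $\OO$ has class number one, and $\OO^\times/\{\pm1\}\cong(\OO/2\OO)^\times$. Hence $X/K=\SO(3)$, and we regard functions on $\SO(3)$ as right $K$-invariant functions on $X$.

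For odd $p$ let $S_p\subset\GG(\Q_p)/K_p$ be the set of the $p+1$ neighbours of the base vertex in the Bruhat--Tits tree. The group $K_p$ acts doubly transitively on $S_p$, and
$$T_pf(g)=p^{-1/2}\sum_{y\in S_p}f(gy).$$
In general $\sqrt n\,T_n$ is a sum of $\sigma_1(n)$ right translations. It acts on every function which is right $K_p$-invariant for all $p\mid n$. The $T_n$ are self-adjoint, commute, and satisfy
\begin{equation}\label{hecke}
T_mT_n=\sum_{d\mid(m,n)}T_{mn/d^2}.
\end{equation}

The space $L^2(X)$ is the sum of the characters $\chi\circ\nr$, with $\chi$ an idele class character and $\chi^2=1$, and of infinite-dimensional irreducible representations $\sigma$. We write $2\nu_\sigma+1$ for the dimension of $\sigma_\infty$. By Jacquet and Langlands \cite{JL}, $\sigma$ corresponds to a holomorphic newform of weight $2\nu_\sigma+2$. By Deligne \cite{D}, its Hecke eigenvalues satisfy
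\begin{equation}\label{deligne}
|\lambda_\sigma(p)|\le2,\qquad|\lambda_\sigma(p^2)|\le3
\end{equation}
at every odd prime $p$ where $\sigma$ is unramified.

Let $f\mapsto f^0$ be the orthogonal projection onto the span of the characters. It is a conditional expectation, so it preserves inequalities between Hermitian matrix-valued functions. We will use the following observation:
\begin{equation}\label{const}
\text{if $f$ is right invariant under $yKy^{-1}\cap y'Ky'^{-1}$, then }f^0=\int f.
\end{equation}
Here $y,y'$ are any finite adelic elements. Indeed, two vertices of a tree lie in a common apartment, and $\nr(1+2\OO_2)$ contains $3$ and $5$. So the reduced norms of this group cover $\widehat\Z^\times$ modulo squares, and only the trivial character can occur in $f$.

Suppose now that $\sigma$ has a $K$-fixed vector. Then its conductor is a bounded power of $2$. If $\sigma\otimes(\chi\circ\nr)$ also has a $K$-fixed vector, then $\chi$ is unramified at every prime (at $2$, because $K_2$ is normal), and so $\chi=1$. Consequently the adjoint lift $\Ad\,\sigma$ is cuspidal on $\GL(3)$ by \cite{GJ}, and it determines $\sigma$ among the representations with a $K$-fixed vector by \cite[Theorem 4.1.2]{Ra}. Both $\sigma$ and $\Ad\,\sigma$ have analytic conductor $O((1+\nu_\sigma)^2)$.

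\subsection{Construction of the Gram Matrix}\label{gram}
From now on $\ell$ is sufficiently large, and we put
$$P=(\log\log\ell)^{128},\qquad Q=(\log\ell)^{1/2},\qquad x=(\log\ell)^{10^4},\qquad t=x^4.$$
Let $p_1<\dots<p_{3r}$ be the primes in $(P,Q]$, where we discard the last one or two if necessary. Define
$$\Omega_i=S_{p_{3i-2}}\sqcup S_{p_{3i-1}}\sqcup S_{p_{3i}},\qquad\Omega=\prod_{i=1}^r\Omega_i,\qquad\LL=\sum_{i=1}^r\frac1{|\Omega_i|}.$$
We identify $y=(y_i)\in\Omega$ with the coset $y_1\cdots y_rK$. Since $|\Omega_i|\le3p_{3i}$, the estimates of Chebyshev and Mertens give
\begin{equation}\label{sizes}
|\Omega|=\ell^{o(1)},\qquad \Big(\frac19-o(1)\Big)\log\log\log\ell\le\LL\le\sum_{P<p\le Q}\frac1p\le\log\log\log\ell.
\end{equation}

Let $\omega\ge0$ be the multiple of the indicator function of the ball of radius $1/\log\ell$ about $1\in\SO(3)$ for which $\int\omega^2=1$. Let $\phi$ be a normalized function of degree $\ell$ which is an eigenfunction of \emph{all} the $T_n$, with eigenvalues $\lambda(n)$. For $g\in X$ define $F(g)\in L^2(\SO(3))$ by
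$$F(g)(h)=\omega(h)\phi(gh).$$
Let $A(g)\colon\C^\Omega\to L^2(\SO(3))$ be the operator whose $y$-th column is $F(gy)$. The Gram matrix of these Hecke translates is
$$G(g)=A(g)^*A(g).$$
For operator-valued functions on $X$ we write
$$\langle\Phi,\Psi\rangle=\frac1{|\Omega|}\int_X\tr(\Psi^*\Phi),\qquad\|\Phi\|^2=\langle\Phi,\Phi\rangle,\qquad\tau(\Phi)=\frac1{|\Omega|}\int_X\tr\Phi.$$
Thus $\tau(G)=\|A\|^2=1$. Let $\mathbf1_{G>t}$ be the spectral projection of $G$ onto its eigenvalues larger than $t$.

\begin{lemma}\label{flat}
We have $\tau(G\,\mathbf1_{G>t})\ll(\log\ell)^{-1/2}$.
\end{lemma}

To prove this we put
$$Y=(1+G)^{1/2},\qquad U=AY^{-1}A^*.$$
The function $U$ takes values in the non-negative operators of finite rank on $L^2(\SO(3))$. Replacing $g$ by $gk$ with $k\in K$ permutes the columns of $A$, so $U$ is $K$-invariant. Let $\QQ$ be the set of primes in $(x,2x]$, and let $R=|\QQ|\asymp x/\log x$. The main step is to improve on \eqref{deligne} for $U$, on average over $\QQ$.

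\begin{lemma}\label{returns}
We have
$$\frac1R\sum_{q\in\QQ}\langle(T_q+T_{q^2})U,U\rangle\ll\frac1{\log\ell}.$$
\end{lemma}

\begin{proof}
Let $w_0$ and $w_\sigma$ be the squared norms of the projections of $U$ onto the constants and onto $\sigma$. Only those $\sigma$ with a $K$-fixed vector occur, and
\begin{equation}\label{spectral}
\langle T_nU,U\rangle=w_0\frac{\sigma_1(n)}{\sqrt n}+\sum_\sigma w_\sigma\lambda_\sigma(n)\ge0\qquad(n\text{ odd}).
\end{equation}
The inequality holds because $\tr(U(g)U(g'))\ge0$ for all $g,g'$.

\emph{Step 1: the weights.} We claim that
\begin{equation}\label{weights}
\sum_\sigma w_\sigma\le1,\qquad w_0\le\ell^{-1+o(1)},\qquad\sum_\sigma w_\sigma\nu_\sigma^4\le\ell^{4+o(1)}.
\end{equation}
The first bound follows from $\|U\|^2=\tau(G^2(1+G)^{-1})\le1$.

For the second, let $\mathcal K=\int_XF(g)F(g)^*\,dg$, which has trace $1$. Let $\rho$ denote right translation. For $\xi\in L^2(\SO(3))$ the Peter--Weyl theorem gives
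$$\langle\mathcal K\xi,\xi\rangle_{L^2}=\|\rho(\omega\bar\xi)\phi\|_2^2\le\frac{\|\omega\xi\|_2^2}{2\ell+1}\le\ell^{-1+o(1)}\|\xi\|_2^2.$$
Since $0\le\int U\le\int AA^*=|\Omega|\mathcal K$, we get $w_0\le|\Omega|\,\|\mathcal K\|_{\mathrm{op}}\le\ell^{-1+o(1)}$.

For the third, let $D$ be a unit vector in the Lie algebra of $\SO(3)$, acting on the right in the variable $g$, and let $s\le2$. Then $D^sF(g)$ is the function $h\mapsto\omega(h)\big((\Ad(h^{-1})D)^s\phi\big)(gh)$. Every $K$-invariant $\psi$ satisfies $\int|\psi(gh)|^2dh=\|\psi\|_2^2$ for all $g$, and $\phi$ has degree $\ell$. So $\|D^sF(g)\|_2\ll\ell^s\|\omega\|_\infty$. It follows that $D^sA$ and $D^sG$ have Hilbert--Schmidt norm at most $\ell^{s+o(1)}$, uniformly on $X$. Differentiating
$$Y^{-1}=\frac2\pi\int_0^\infty(1+u^2+G)^{-1}\,du$$
gives the same bound for $D^sY^{-1}$. Thus $\|D^2U\|\le\ell^{2+o(1)}$. The Casimir operator acts on $\sigma$ by a fixed multiple of $\nu_\sigma(\nu_\sigma+1)$, so \eqref{weights} follows.

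\emph{Step 2: a sum over all $n$.} We claim that
\begin{equation}\label{alln}
\sum_{n\le\ell^{3/2},\ n\text{ odd}}n^{-1/2}\langle T_nU,U\rangle\le\ell^{1/2+o(1)}.
\end{equation}
By the positivity in \eqref{spectral} we may instead sum over all odd $n$, with the weight $\exp(-n\ell^{-3/2})$. The constants then contribute $O(w_0\ell^{3/2})$. For each $\sigma$, Mellin inversion and the convexity bound for $L(s,\sigma)$ (see \cite[Chapter 5]{IK}) give
$$\sum_{n\text{ odd}}\lambda_\sigma(n)n^{-1/2}\exp(-n\ell^{-3/2})\ll_\epsilon\ell^\epsilon(1+\nu_\sigma)^{1/2+\epsilon}.$$
Now \eqref{alln} follows from \eqref{weights} and H\"older's inequality.

\emph{Step 3: amplification.} Put
$$h_\sigma=\frac1R\sum_{q\in\QQ}\big(\lambda_\sigma(q)+\lambda_\sigma(q^2)\big).$$
Call $\sigma$ \emph{exceptional} if it has a $K$-fixed vector, $\nu_\sigma\le\ell^2$ and $h_\sigma>2/\log\ell$. We show that $w_\sigma\ll\ell^{-1/5}$ for such $\sigma$.

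By \eqref{hecke} and \eqref{deligne} we have $\lambda_\sigma(q)+\lambda_\sigma(q^2)\le3|\lambda_\sigma(q)|-1$. So the average of $|\lambda_\sigma(q)|$ over $\QQ$ exceeds $1/3$. Let $\varepsilon_q$ be the sign of $\lambda_\sigma(q)$, and let $j$ be the largest integer with $L:=(2x)^j\le\ell^{3/4}$. Then
$$w_\sigma\le\frac{9^j}{R^{2j}}\Big\langle\Big(\sum_q\varepsilon_qT_q\Big)^{2j}U,U\Big\rangle\le\frac{9^j}{R^{2j}}\Big\langle\Big(\sum_qT_q\Big)^{2j}U,U\Big\rangle,$$
where the second inequality uses \eqref{hecke} and the positivity in \eqref{spectral}.

By \eqref{hecke}, a product $T_{q_1}\cdots T_{q_{2j}}$ is a sum of at most $4^j$ operators $T_n$, where $q_1\cdots q_{2j}/n$ is the square of an integer. An integer $n$ with $2j-2i$ prime factors arises from at most $(2j)!R^i$ tuples, and $\sqrt n\le(2x)^{j-i}$. Hence the coefficient of $T_n$ in $(\sum_qT_q)^{2j}$ is at most $4^j(2j)!\,Ln^{-1/2}$, and only $n\le L^2$ occur. By \eqref{alln},
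$$w_\sigma\le\Big(\frac{24\,jx}{R}\Big)^{2j}L^{-1}\ell^{1/2+o(1)}\le(\log\ell)^{3j}\ell^{-1/4+o(1)}\ll\ell^{-1/5}.$$
Here we used $jx/R\ll\log\ell$ and $(\log\ell)^j\le L^{1/10^4}$.

\emph{Step 4: the number of exceptional $\sigma$.} We use the large sieve of Thorner and Zaman \cite[Theorem 1.1 and the remarks after it]{TZ}. Let $\mathfrak F_m(C)$ be the set of cuspidal representations of $\GL(m)$ over $\Q$, with normalized unitary central character, of analytic conductor at most $C$. Then $|\mathfrak F_m(C)|\ll_\epsilon C^{2m+\epsilon}$, and for all complex numbers $\beta(n)$,
$$\sum_{\pi\in\mathfrak F_m(C)}\Big|\sum_{\substack{n\le N\\(n,\mathfrak q_\pi)=1}}\beta(n)\lambda_\pi(n)\Big|^2\ll_\epsilon(NC)^\epsilon\big(N+C^{m^2+m}|\mathfrak F_m(C)|\big)\sum_{n\le N}|\beta(n)|^2,$$
where $\mathfrak q_\pi$ is the conductor. We take $m\in\{2,3\}$ and $C\asymp\ell^4$. Let $j$ now be the smallest integer with $N:=(2x)^j\ge\ell^{80}$, and let $\beta$ be the indicator function of the products of $j$ distinct primes of $\QQ$. The right side is then $O_\epsilon(N^{1+\epsilon}R^j/j!)$.

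If $\sigma$ is exceptional, then either the transfer of $\sigma$ to $\GL(2)$ or $\Ad\,\sigma$ is a representation $\pi$ with
$$S:=\sum_{q\in\QQ}\lambda_\pi(q)>\frac R{\log\ell}.$$
On the circle $|z|=j/S$ we have
$$\prod_{q\in\QQ}(1+\lambda_\pi(q)z)=e^{Sz}\big(1+O(Rj^2/S^2)\big),\qquad Rj^2/S^2=o(j^{-1/2}).$$
We extract the coefficient of $z^j$ by Cauchy's formula. By Stirling's formula this gives $\sum_n\beta(n)\lambda_\pi(n)=(1+o(1))S^j/j!$. By \S\ref{adelic}, $\pi$ determines $\sigma$. So the number of exceptional $\sigma$ is
$$\ll_\epsilon N^{1+\epsilon}\,\frac{j!\,(\log\ell)^{2j}}{R^j}\le N^\epsilon(\log\ell)^{4j}\le N^{\epsilon+4/10^4}\ll\ell^{1/10},$$
if $\epsilon$ is small enough.

\emph{Step 5: conclusion.} By \eqref{spectral} the average in the lemma equals $O(xw_0)+\sum_\sigma w_\sigma h_\sigma$, and $h_\sigma\le5$. The exceptional $\sigma$ have total weight $O(\ell^{-1/10})$ by Steps 3 and 4. Those with $\nu_\sigma>\ell^2$ have total weight at most $\ell^{-4+o(1)}$ by \eqref{weights}. All the others have $h_\sigma\le2/\log\ell$.
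\end{proof}

\begin{proof}[Proof of Lemma \ref{flat}]
Put $Z=Y\mathbf1_{G>t}$ and $V=AY^{-1/2}$, so that
$$A=VY^{1/2},\qquad A\mathbf1_{G>t}=VZ^{1/2},\qquad U=VV^*.$$
Let unprimed and primed letters denote values at two points $g$ and $g'$. The Cauchy--Schwarz inequality for the trace gives
$$\big|\tr\big((A\mathbf1_{G>t})^*A'\big)\big|\le\|V^*V'\|_{\HS}\|Y'^{1/2}Z^{1/2}\|_{\HS}=\tr(UU')^{1/2}\tr(Y'Z)^{1/2}.$$
Let $n\in\{q,q^2\}$ with $q\in\QQ$. Since $q>Q$, we have $T_nA=\lambda(n)A$. We sum the last inequality over the translates $g'$ of $g$ which occur in $T_n$, integrate over $g$, and apply Cauchy--Schwarz again. This gives
\begin{equation}\label{key}
|\lambda(n)|\,\tau(G\mathbf1_{G>t})=|\langle T_nA,A\mathbf1_{G>t}\rangle|\le\langle T_nU,U\rangle^{1/2}\langle T_nY,Z\rangle^{1/2}.
\end{equation}

We claim that $\langle T_nY,Z\rangle\ll1$. We have $\|Z\|^2\le\|Y\|^2=2$, so by \eqref{deligne} the infinite-dimensional representations contribute at most $6$. It remains to bound $\langle T_nY^0,Z^0\rangle$. By \eqref{const}, applied to each entry, $G^0$ is the constant matrix $\int G$. The inequalities $0\le Y\le1+G$ and $0\le Z\le2t^{-1/2}G$ therefore give
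$$\langle T_nY^0,Z^0\rangle\le\frac{2\sigma_1(n)}{\sqrt{nt}}\,\tau\big((1+G^0)G^0\big)\ll\frac{1+\tau((G^0)^2)}{x}.$$
The entries of $G^0$ are the inner products of the translates $\rho(y)\phi$. They are values of the spherical function attached to $\lambda$, so $G^0$ is a tensor product of matrices indexed by the sets $\Omega_i$. These matrices have diagonal entries $1$. The entry at two distinct points of $S_p$ is $(p\lambda(p^2)-1)/(p^2+p)$. The entry at a point of $S_p$ and a point of $S_{p'}$, with $p\neq p'$, is $\lambda(p)\lambda(p')\sqrt{pp'}/((p+1)(p'+1))$. By \eqref{deligne} and \eqref{sizes},
$$\tau((G^0)^2)=\prod_{i=1}^r\big(1+O(1/|\Omega_i|)\big)\le e^{O(\LL)}\le x.$$
This proves the claim.

Finally, $\lambda(q)^2-\lambda(q^2)=1$ implies $|\lambda(q)|+|\lambda(q^2)|\ge1/2$. We add \eqref{key} for $n=q$ and $n=q^2$, average over $q\in\QQ$, and apply Cauchy--Schwarz and Lemma \ref{returns}.
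\end{proof}

\section{Local Relations at Small Primes}
In this section $a$ is a real function on $\SO(3)$ with
\begin{equation}\label{test}
\int a=0,\qquad\|a\|_\infty\le1,\qquad\Lip(a)\le1.
\end{equation}
For $g\in X$ let $a_g$ be the operator on $\C^\Omega$ of multiplication by $y\mapsto a(gy)$. For each $i$ let $e_i\in\C^{\Omega_i}$ be any real unit vector which is constant on each of the three sets $S_p\subset\Omega_i$. Note that $e_i(y)^2\le1/(p+1)$ for $y\in S_p$. We define
$$\Pi=\bigotimes_{i=1}^r(1-e_ie_i^*),\qquad\eta=(\log\log\ell)^{-1/20}.$$

\begin{lemma}\label{sparse}
For every $g\in X$, the number of eigenvalues of $\Pi a_g\Pi$ of absolute value larger than $2\eta$ is at most
$$5|\Omega|\exp\big(-(\log\log\ell)^2\big).$$
\end{lemma}

We first show that $a$ oscillates on the neighbours at one prime, and on the neighbours at two primes.

\begin{lemma}\label{bilinear}
Let $p,q>P$ be distinct primes, and let $g\in X$. Then
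\begin{enumerate}
\item $\displaystyle\frac1{p+1}\sum_{y\in S_p}a(gy)\ll P^{-1/5}$;
\item the matrix $\big(a(gyz)\big)_{y\in S_p,\,z\in S_q}$ has operator norm $O(P^{-1/16}\sqrt{pq})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $M_p=\sqrt p\,T_p/(p+1)$. By \eqref{deligne} it has norm at most $2/\sqrt p$ on the orthogonal complement of the characters. Thus $\|M_pa\|_2^2\le4/p$. The function $M_pa$ is $1$-Lipschitz on the three-dimensional manifold $\SO(3)$, so $\|M_pa\|_\infty^5\ll\|M_pa\|_2^2$. This proves (1).

For (2), let $b(g)$ be the average of
$$a(gyz)\,a(gy'z)\,a(gyz')\,a(gy'z')$$
over $y,y'\in S_p$ and $z,z'\in S_q$. Then $(p+1)^2(q+1)^2b(g)$ is the sum of the fourth powers of the singular values of the matrix. The function $b$ is non-negative, $K$-invariant and $4$-Lipschitz. Put $\psi_{z,z'}(g)=a(gz)a(gz')$. Then $\int b$ is the average over $z,z'$ of $\|M_p\psi_{z,z'}\|_2^2$, and by \eqref{const},
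$$\|M_p\psi_{z,z'}\|_2^2\le\frac4p+\Big(\int\psi_{z,z'}\Big)^2.$$
By double transitivity, $\int\psi_{z,z'}$ takes the same value $\theta$ for all $z\ne z'$. Moreover
$$\frac{\|a\|_2^2+q\theta}{q+1}=\|M_qa\|_2^2\in[0,4/q],$$
so $\theta\ll1/q$. The pairs with $z=z'$ form a proportion $1/(q+1)$ of all pairs. Hence $\int b\ll1/P$. The Lipschitz bound now gives $\|b\|_\infty^4\ll1/P$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{sparse}]
Let $j=\lceil P^{1/64}\rceil=\lceil(\log\log\ell)^2\rceil$ and $J=P^{1/32}$. We will show that
\begin{equation}\label{moment}
\frac1{|\Omega|}\tr\,(\Pi a_g\Pi)^{2j}=\frac1{|\Omega|}\sum_{o\in\Omega}\|(\Pi a_g\Pi)^j\delta_o\|_2^2\le5\eta^{2j},
\end{equation}
where $\delta_o$ is the unit vector at $o$. The proportion of eigenvalues in question is then at most $5\cdot4^{-j}$, which is enough.

For $o\in\Omega$ put $\kappa_i=e_i(o_i)$ and $\LL(o)=\sum_i\kappa_i^2$. If $o$ is chosen uniformly at random, then the $\kappa_i^2$ are independent, lie in $[0,1/P]$, and have means $1/|\Omega_i|$. By Chernoff's inequality, the proportion of $o$ with $\LL(o)<\frac{19}{20}\LL$ is at most $\exp(-P\LL/800)\le\eta^{2j}$. Each such $o$ contributes at most $1$ to the sum in \eqref{moment}. We fix one of the remaining points $o$. By \eqref{sizes}, and since $19/360>1/20$,
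\begin{equation}\label{goodroot}
e^{-\LL(o)/2}=o(\eta),\qquad\LL(o)\le\log P.
\end{equation}

For $I\subset\{1,\dots,r\}$ let $H_I$ be the space of functions supported on the points which differ from $o$ exactly in the coordinates $i\in I$. Then $\C^\Omega=\bigoplus_IH_I$. Let $\mathbf1_J$ be the projection onto the sum of the $H_I$ with $|I|\le J$.

\emph{Step 1: a norm bound near $o$.} We claim that
\begin{equation}\label{local}
\|\Pi a_g\mathbf1_J\Pi\|_{\mathrm{op}}\le\eta.
\end{equation}
Let $u_i=(e_i-\kappa_i\delta_{o_i})/\sqrt{1-\kappa_i^2}$. This is a unit vector which vanishes at $o_i$. Let $E_i$ be the projection $u_iu_i^*$, acting in the $i$-th coordinate, and put $\Pi_0=\prod_i(1-E_i)$. The operators $a_g$, $E_i$ and $\Pi_0$ preserve every $H_I$, and $E_i$ vanishes on $H_I$ unless $i\in I$.

We have
\begin{equation}\label{blocks}
\|E_ia_gE_l\|_{\mathrm{op}}\ll P^{-1/16}\qquad\text{for all }i,l.
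\end{equation}
To see this, fix the coordinates other than $i$ and $l$, and absorb them into $g$. If $i\ne l$, the norm is that of the matrix $\big(u_i(y)a(gyz)u_l(z)\big)$ with $y\in\Omega_i$ and $z\in\Omega_l$. This matrix has nine blocks, and $u_i\ll p^{-1/2}$ on $S_p$, so Lemma \ref{bilinear}(2) applies to each block. If $i=l$, the norm is $|\sum_yu_i(y)^2a(gy)|$. Up to an error $O(1/P)$, this sum is a convex combination of three of the averages in Lemma \ref{bilinear}(1).

Now $1-\Pi_0$ is the sum of the mutually orthogonal projections $E_i\prod_{l<i}(1-E_l)$. At most $|I|$ of these are non-zero on $H_I$. So \eqref{blocks} gives
$$\|(1-\Pi_0)a_g\mathbf1_J(1-\Pi_0)\|_{\mathrm{op}}\ll JP^{-1/16}=P^{-1/32}.$$
On the other hand $(1-u_iu_i^*)e_i=\kappa_i\delta_{o_i}$, so that
$$\Pi_0\Pi\Pi_0=\bigotimes_{i=1}^r\big(1-u_iu_i^*-\kappa_i^2\delta_{o_i}\delta_{o_i}^*\big).$$
This operator preserves $H_I$, and its norm there is at most $\prod_{i\notin I}(1-\kappa_i^2)$. Therefore
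$$\|\Pi\Pi_0\mathbf1_J\|_{\mathrm{op}}^2\le e^{-\LL(o)+J/P}.$$
We insert these two bounds into
$$a_g\mathbf1_J=(1-\Pi_0)a_g\mathbf1_J(1-\Pi_0)+\Pi_0\mathbf1_Ja_g+(1-\Pi_0)a_g\mathbf1_J\Pi_0.$$
The left side of \eqref{local} is thus $O(P^{-1/32}+e^{-\LL(o)/2})$, which is $o(\eta)$ by \eqref{goodroot}.

\emph{Step 2: propagation.} Let $W$ act on $H_I$ as the scalar $2^{|I|}$. It commutes with $a_g$. It is the tensor product of the diagonal matrices $W_i$ with entry $1$ at $o_i$ and $2$ elsewhere. An idempotent $T\ne0,1$ on a Hilbert space satisfies $\|1-T\|_{\mathrm{op}}=\|T\|_{\mathrm{op}}$ (see \cite{Sz}). Hence
$$\|W_i(1-e_ie_i^*)W_i^{-1}\|_{\mathrm{op}}^2=\|W_ie_i\|_2^2\,\|W_i^{-1}e_i\|_2^2=1+\tfrac94\kappa_i^2(1-\kappa_i^2).$$
By \eqref{goodroot}, $\|W\Pi W^{-1}\|_{\mathrm{op}}\le e^{2\LL(o)}\le P^2$.

Put $\psi_0=\Pi\delta_o$ and $\psi_{s+1}=\Pi a_g\psi_s$. Then $\psi_j=(\Pi a_g\Pi)^j\delta_o$ and $\|W\psi_s\|_2\le P^{2(s+1)}$. So $\|(1-\mathbf1_J)\psi_s\|_2\le2^{-J}P^{2(s+1)}$. Since $\psi_s=\Pi\psi_s$, the bound \eqref{local} gives
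$$\|\psi_{s+1}\|_2\le\eta\|\psi_s\|_2+2^{-J}P^{2(s+1)}.$$
It follows that $\|\psi_j\|_2\le\eta^j+j2^{-J}P^{2j}\le2\eta^j$, because $j\log(P^2/\eta)=o(J)$. This proves \eqref{moment}.
\end{proof}

\section{Equidistribution}
\subsection{Final Bound}
We combine the last two sections to bound both the diagonal and the off-diagonal matrix coefficients.

\begin{lemma}\label{pair}
Let $\phi_1,\phi_2$ be normalized functions of degree $\ell$, not necessarily distinct, each of which is an eigenfunction of all the $T_n$. If $a$ is real and satisfies \eqref{test}, then
$$\int a\,\phi_1\overline{\phi_2}\ll(\log\log\ell)^{-1/20}.$$
\end{lemma}

\begin{proof}
We may assume that $\ell$ is large. For $s=1,2$ let $\lambda_s$, $A_s$ and $G_s$ be attached to $\phi_s$ as in \S\ref{gram}. If $e_i$ takes the value $c_p$ on $S_p\subset\Omega_i$, then
$$\sum_{y\in\Omega_i}e_i(y)\phi_s(gy)=\Big(\sum_pc_p\sqrt p\,\lambda_s(p)\Big)\phi_s(g)\qquad\text{for all }g\in X.$$
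We choose the real unit vector $e_i$ so that the bracket vanishes for both $s=1$ and $s=2$. This is possible because it imposes two real linear conditions on three unknowns. With this choice
$$A_s(g)=A_s(g)\Pi\qquad(s=1,2).$$

Let $\mathbf a$ denote the function $g\mapsto a_g$. By the invariance of the measure on $X$,
$$\langle A_1\mathbf a,A_2\rangle=\int_X\int_{\SO(3)}a(g)\,\omega(h)^2\,(\phi_1\overline{\phi_2})(gh)\,dh\,dg=\int a\,\phi_1\overline{\phi_2}+O\Big(\frac1{\log\ell}\Big).$$
The left side equals $\langle A_1\Pi\mathbf a\Pi,A_2\rangle$. Let $E(g)$ be the spectral projection of $\Pi a_g\Pi$ onto its eigenvalues of absolute value larger than $2\eta$. Since $\|A_1\|=\|A_2\|=1$ and $\|\Pi a_g\Pi\|_{\mathrm{op}}\le1$, we have
$$|\langle A_1\Pi\mathbf a\Pi,A_2\rangle|\le2\eta+\|A_1E\|.$$
Finally $G_1\le t+G_1\mathbf1_{G_1>t}$, so Lemmas \ref{sparse} and \ref{flat} give
$$\|A_1E\|^2=\tau(G_1E)\le t\,\tau(E)+\tau(G_1\mathbf1_{G_1>t})\ll(\log\ell)^{-1/2}.$$
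Here we used that $t$ is a fixed power of $\log\ell$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
After taking real and imaginary parts, subtracting the mean and rescaling, we may assume that $a$ is real and satisfies \eqref{test}. The space of functions of degree $\ell$ is $\HH_\ell\otimes\HH_\ell^*$, and the Hecke operators act on the first factor. They are self-adjoint and commute with $T_n$. By Theorem \ref{mult}, an eigenspace of $T_n$ therefore splits into $O(n^3)$ joint eigenspaces of all the Hecke operators. So we can write
$$\phi=\sum_{s=1}^mc_s\phi_s,\qquad m\ll n^3,\qquad\sum_s|c_s|^2=1,$$
where the $\phi_s$ are orthonormal joint eigenfunctions of degree $\ell$. By Lemma \ref{pair},
$$\Big|\int a|\phi|^2\Big|\ll\Big(\sum_s|c_s|\Big)^2(\log\log\ell)^{-1/20}\le m(\log\log\ell)^{-1/20},$$
which proves the theorem.
\end{proof}

\subsection{Remark}
We have not optimized the exponent $1/20$, but the double logarithm comes from the shape of the argument. Lemma \ref{returns} needs $|\Omega|$ to be at most a small power of $\ell$, so the primes used in $\Omega$ have product at most $\ell^{O(1)}$. The saving in Lemma \ref{sparse} is a power of $\prod_p(1-1/p)$ over these primes, and this product is then $\gg1/\log\log\ell$. For eigenfunctions of all the Hecke operators, the Lindel\"of hypothesis gives the much stronger rate $\ell^{-1/2+\epsilon}$ on the sphere \cite{SG}.

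\end{document}
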